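\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\F{\mathbf{F}}
\def\T{\mathbf{T}}
\def\A{\mathbf{A}}
\def\LL{\mathbf{L}}
\def\OL{\mathcal{O}}
\def\W{\mathcal{W}}
\def\m{\mathfrak{m}}
\def\eps{\epsilon}
\def\ph{\varphi}
\def\rbar{\overline{r}}
\def\rhobar{\overline{\rho}}
\def\Nbar{\overline{N}}
\def\GSp{\mathrm{GSp}}
\def\Sp{\mathrm{Sp}}
\def\Fil{\mathrm{Fil}}
\def\Rmin{R^{\mathrm{min}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Integral modularity lifting for non-ordinary Siegel modular forms of weight two}
\author{Claude}
\date{Autonomous unpublished manuscript}
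\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

We identify the Hecke algebra of Siegel modular forms of weight $(2,2)$, torsion included, with a ring of finite flat Galois deformations. The forms need not be ordinary. Let $p\ge 7$, and let $\OL$ be the ring of integers of a sufficiently large finite extension $E/\Q_p$, with uniformizer $\varpi$ and residue field $k$. Here is a sample consequence of our results.

\begin{theorem}\label{thm:sample}
Let $r:G_\Q\to\GSp_4(\OL/\varpi^n)$ be continuous, with similitude character $\eps^{-1}$. Assume the following.
\begin{enumerate}
\item $\rbar$ satisfies the big image, neatness and ramification hypotheses of \cite[Assumptions 4.1--4.3]{CG}, and $r$ is minimally ramified away from $p$.
\item $r|G_{\Q_p}$ is finite flat, and the Fontaine--Laffaille module of $\rbar|G_{\Q_p}$ satisfies
\[\Fil^1\cap\ph_1(\Fil^1)=0.\tag{$\dagger$}\]
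\item $\rbar$ comes from a Katz cuspidal eigenform of weight $(2,2)$ and minimal level, whose eigenvalue for the Hecke operator $Q_{p,2}$ is not $\pm1$.
\end{enumerate}
Then $r$ comes from a cuspidal eigenform of the same weight and level, with coefficients in $\OL/\varpi^n$, which is non-zero modulo $\varpi$. The same is true with $\OL$ in place of $\OL/\varpi^n$.
\end{theorem}

The eigenvalue of $Q_{p,2}$ is allowed to be zero, and this is the case of most interest.

To state the main result, let $K=\prod K_x\subset\GSp_4(\mathbb A^\infty)$ be a neat level which is hyperspecial outside a finite set $S\not\ni p$. Let $X/\OL$ be a smooth toroidal compactification of the Siegel threefold of level $K$, with boundary $\infty$, and let $\omega$ be the determinant of the Hodge bundle. Let $f\in H^0(X_k,\omega^2(-\infty))$ be an eigenform for $Q_{p,2}$ and the Hecke operators outside $S\cup\{p\}$. It determines a maximal ideal $\m$ of the polynomial algebra on these operators, and a Galois representation $\rbar$. Put
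\[H=H^0(X,\omega^2(-\infty)\otimes E/\OL)_\m^\vee,\]
and let $\T\subset\mathrm{End}_\OL(H)$ be generated by the Hecke operators outside $S\cup\{p\}$. If $\rbar$ is absolutely irreducible, it lifts to a representation $r_\m:G_\Q\to\GSp_4(\T)$.

\begin{theorem}\label{thm:main}
Suppose that $\rbar$ is absolutely irreducible with similitude $\eps^{-1}$, that it has big image in the sense of \cite[Assumption 4.1]{CG}, and that $Q_{p,2}f\ne\pm f$. Then $\rbar|G_{\Q_p}$ is finite flat. Suppose further that either
\begin{enumerate}
\item[(a)] $\rbar|G_{\Q_p}$ satisfies $(\dagger)$, or
\item[(b)] $H^2(X,\omega^2(-\infty))_\m$ is $\OL$-torsion free.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item The representation $r_\m|G_{\Q_p}$ is finite flat.
\item Suppose that $\rbar$ also satisfies \cite[Assumptions 4.2, 4.3]{CG} and that $K$ is the minimal level of \cite[\S6.3]{CG}. Let $\Rmin$ classify the deformations with similitude $\eps^{-1}$ which are finite flat at $p$ and minimal elsewhere. Then $\Rmin\to\T$ is an isomorphism, and $H$ is free over $\T$.
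\end{enumerate}
\end{theorem}

Part (1) holds at every tame level, and with no nilpotent ideal.

The proof has two stages. We first show that $r_\m$ is finite flat \emph{up to embedded components} of the local deformation space, uniformly in the level (Theorem~\ref{thm:localglobal}). We then patch with no condition at $p$. The patched module turns out to be Cohen--Macaulay, so it has no embedded components.

\subsection{Comparison with previous methods}
Calegari and Geraghty \cite{CG} prove an integral $R=\T$ theorem for ordinary forms of weight $(j,2)$ with $j\ge4$. For $j=2$ their theorem is conditional on the vanishing of an $H^2$, which is verified for large $p$ in the setting of \cite{CGH}. Boxer, Calegari, Gee and Pilloni \cite{BCGP,BCGP2} prove lifting theorems in weight $(2,2)$ for ordinary representations in characteristic zero. In \cite{CG} and \cite{BCGP}, the local condition at $p$ is established by exhibiting two unramified lines. This is the doubling method of Wiese \cite{Wiese} and \cite{CG0}. A supersingular representation has no unramified line.

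We use doubling in two other ways. A form of weight $2$ modulo $p$ gives two independent forms of weight $p+1$, and this prevents the operator $Q_{p,2}$ in weight $p+1$ from being a function of the local Galois representation. One of the two is the non-ordinary form observed in \cite[Remark 8.18]{CG}. A rigidity statement for Wach lattices (Proposition~\ref{prop:rigid}) shows that this can only happen on the finite flat locus. To work modulo $p^n$, we use that the generic point of the finite flat locus modulo $p$ is always ordinary \emph{as a $(\ph,\Gamma)$-module}, even when its Galois representation is irreducible. The classical doubling argument can be run at that point.

Our moduli of lattices follow Kisin \cite{Kisin} and Emerton--Gee \cite{EG}. The congruence between elementary divisors and Hodge--Tate weights used in \S\ref{sec:algebra} is the Wach module form of a result of Gee--Kisin; see \cite{BGK,GL}. Proposition~\ref{prop:qexp} adapts computations from \cite[\S8]{CG}. Theorem~\ref{thm:vanishing} uses the classical device of turning a class killed by Frobenius into a differential form. For related uses of differential operators on the Siegel threefold, see \cite{Ortiz}.

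\subsection{Abelian surfaces}
If $\rbar=H^1(A_{\overline\Q},\F_p)$ for an abelian surface $A$ with good reduction at $p$, then the module in $(\dagger)$ is $H^1_{\mathrm{dR}}(A_{\F_p})$. In a basis adapted to the filtration, ordinarity is the invertibility of one $2\times2$ block of the matrix of divided Frobenius. Condition $(\dagger)$ is the invertibility of an adjacent block. It is therefore open and dense. It always holds for superspecial reduction, where $\Fil^1=\im\ph$. For a given level, the alternative hypothesis (b) holds for all but finitely many $p$.

We have not removed the need for one of (a) and (b), or the hypothesis $Q_{p,2}f\neq\pm f$. In the ordinary case the latter is the condition $\alpha^2\beta^2\ne1$ of \cite{CG}. We also do not address residual modularity.

\subsection{Results of Arthur}
Through the results quoted in \S\ref{sec:siegel}, we rely on Arthur's classification for $\GSp_4$, exactly as \cite{CG} does. See \cite{GT} for the results on which this classification depends.

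\section{Notation}\label{sec:notation}

The cyclotomic character $\eps$ has Hodge--Tate weight $-1$. A representation of $G_{\Q_p}$ over a finite ring is \emph{finite flat}, or simply \emph{flat}, if its dual is the generic fibre of a finite flat group scheme. Over a complete local ring, we ask this of all finite quotients.

\subsection{Wach lattices}
Give $\Z_p[[\pi]]$ its usual actions of $\ph$ and $\Z_p^\times$. The invariants of $\F_p^\times$ are $\Z_p[[u]]$, where $u=-p+\sum_{a\in\F_p}(1+\pi)^{[a]}$. Let $v=u+p$, let $\gamma=1+p\in\Z_p^\times$, let $\Gamma$ be the closed subgroup that $\gamma$ generates, and put
\[\partial=(\gamma-1)/u.\]
Then $\ph(u)$ is a unit times $uv^{p-1}$. Also $\partial u$ is divisible by $v$, and $\partial u\equiv-u \bmod (p,u^2)$.

Let $A$ be an $\OL/\varpi^n$-algebra, and let $D$ be a projective \'etale $(\ph,\Gamma)$-module over $A((u))$. For finite $A$, this is the same as a Galois representation. A \emph{Wach lattice} in $D$ is a finite projective $A[[u]]$-module $N$ with $N[1/u]=D$ and $\partial N\subset N$. We write $\ph^*N$ for the lattice spanned by $\ph(N)$. The operator $\partial$ induces an $A$-linear endomorphism $\Theta$ of $N/vN$. We say that $N$ has \emph{height one} if $vN\subset\ph^*N\subset N$. We use the following facts.

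\begin{enumerate}
\item[(W1)] \cite{Berger} A lattice in a crystalline representation has a canonical Wach lattice $N$ over $\OL[[u]]$, compatible with duals and tensor products, and $(N/uN)[1/p]=D_{\mathrm{cris}}$. If the Hodge--Tate weights are $h_1\le h_2\le\dots$, then $\ph N\subset v^{h_1}N$, and at the prime $v$ the elementary divisors of $\ph^*N$ in $N$ are the $v^{h_i}$.
\item[(W2)] \cite{FL,Wach} For finite $A$, a representation is flat if and only if it has a Wach lattice $N$ of height one. Its Fontaine--Laffaille module is then $N/uN$. Here $\Fil^1$ is the image of $\{x:\ph x\in vN\}$, and $\ph_1=\ph/v$.
\item[(W3)] \cite[\S\S3.1, 3.2, 4.8]{EG} The lattices in $D$ with $v^hN\subset\ph^*N\subset v^{-h}N$ form a proper algebraic space over $A$. The isomorphisms between two $(\ph,\Gamma)$-modules form an affine scheme. If $B$ is a crystalline lifting ring, the system of $(\ph,\Gamma)$-modules over the finite quotients of $B/\varpi^n$ comes from a $(\ph,\Gamma)$-module over $(B/\varpi^n)((u))$.
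\end{enumerate}

In (W1), $\gamma$ acts by $(1+p)^j$ on $v^j\ph^*N/v^{j+1}\ph^*N$. Hence the eigenvalues of $\Theta$ are
\[\theta(h_i):=(1-(1+p)^{-h_i})/p\equiv h_i\pmod p.\]

Let $\LL$ be the Wach lattice of $\eps^{-1}$. We call $D$ \emph{symplectic} if it has rank four and is given a perfect alternating pairing to $\LL[1/u]$. A lattice is \emph{self-dual} if it pairs perfectly with itself to $\LL$.

\begin{df}
Let $w$ be a positive multiple of $p-1$. A self-dual Wach lattice $N$ is \emph{$w$-admissible} if $v^w\ph$ preserves both $N$ and $\wedge^2N$, and the characteristic polynomial of $\Theta$ has roots $\theta(-w)$, $\theta(0)$, $\theta(1)$, $\theta(w+1)$. We then put
\[U(N)=\tr(v^w\ph\mid N/u),\qquad Z_2(N)=\tr(v^w\ph\mid \wedge^2N/u).\]
\end{df}

\section{Some semilinear algebra}\label{sec:algebra}

In this section the coefficient ring is an algebraically closed field $\kappa$ of characteristic $p$, and $D$ is symplectic. Thus $v=u$. For $x$ in a Wach lattice $N$, we have
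\begin{equation}\label{eq:basic}
\partial(u^jx)\equiv u^j(\partial-j)x \bmod u^{j+1}N,\qquad \partial\ph x=u^{p-1}\ph\,\partial x.
\end{equation}
Write $\Nbar=N/uN$ and $\Phi=\ph^*N$. Then $\ph$ induces an isomorphism $\Nbar\to\Phi/u\Phi$. Let $\Nbar_c$ be the generalized $c$-eigenspace of $\Theta$.

Choose a basis $n_i$ of $N$ such that the $u^{a_i}n_i$ form a basis of $\Phi$, with $a_1\le\dots\le a_4$. We call $(a_i)$ the \emph{type} of $N$. Let $C_j\subset\Nbar$ be the image of $N\cap u^{-j}\Phi$. It is spanned by the $n_i$ with $a_i\le j$. By \eqref{eq:basic}, $\Theta$ preserves $C_j$ and acts by $j$ on $C_j/C_{j-1}$. So the eigenvalues of $\Theta$ are the $a_i$ modulo $p$.

\subsection{Comparing two lattices}
In this section, ``admissible'' means $(p-1)$-admissible. The type of an admissible lattice is $(1-a,1-b,b,a)$, where $1\le b\le a\le p$, $a+b\le p+1$, and $a,b$ are congruent to $0$ or $1$. It is therefore
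\[(0,0,1,1)\quad\text{or}\quad(1-p,0,1,p).\]
Let $\ph_-$ be the endomorphism of $\Nbar$ or of $\wedge^2\Nbar$ induced by $u^{p-1}\ph$. On both spaces it is zero for the first type and has rank one for the second. The adjoint of $\Theta$ is $1-\Theta$, so $\Nbar_0$ and $\Nbar_1$ are Lagrangian.

Let $N$ be admissible. A \emph{comparison} with $N$ is a pair $(N',\sigma)$ of one of two kinds.
\begin{enumerate}
\item[(i)] $N'\ne N$ is an admissible lattice in $D$, and $\sigma$ is the identity of $D$.
\item[(ii)] $N'=N$, and $\sigma\in\mathrm{End}(D)$ is such that $(1+\varepsilon\sigma)N[\varepsilon]$ is an admissible lattice over $\kappa[\varepsilon]/\varepsilon^2$ different from $N[\varepsilon]$.
\end{enumerate}
If there are no comparisons, the scheme of admissible lattices in $D$ is the reduced point $N$.

\begin{lemma}\label{lem:compare}
For any comparison, $u\sigma$ induces a non-zero map $Y:\Nbar'\to\Nbar$. This map kills $\Nbar'_0$ and has image in $\Nbar_0$. If $y\in N$ lifts $Yx$, then
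\begin{equation}\label{eq:Y}
\ph y\in N\qquad\text{and}\qquad \ph y\equiv Y\ph_-x \bmod uN.
\end{equation}
Unless we are in case {\rm(i)} with $Y$ of rank two, \eqref{eq:Y} also holds for a map $\wedge^2\Nbar'\to\wedge^2\Nbar$ whose image contains $(\im Y)\wedge\Nbar_0$.
\end{lemma}

\begin{proof}
In both cases $\sigma N'\not\subset N$, while
\[(\partial\sigma-\sigma\partial)N'\subset N,\qquad(\ph\sigma-\sigma\ph)N'\subset u^{1-p}N.\]
Let $m\ge1$ be minimal with $u^m\sigma N'\subset N$, and let $Y$ be the reduction of $u^m\sigma$. For $x\in N'$ and $y=u^m\sigma x$, we have
\[\ph y\in u^{pm}(\sigma\ph x+u^{1-p}N)\subset u^{(p-1)(m-1)}N.\]
If $y\notin uN$, then $\ph y\notin u\Phi\supset u^{p+1}N$. Hence $m\le2$. By \eqref{eq:basic}, $(\Theta+m)Y=Y\Theta$. Both operators $\Theta$ have eigenvalues $0$ and $1$. So $m=1$, and $Y$ has the stated kernel and image. The last display now gives \eqref{eq:Y}. The choice of lift does not matter, because $\ph(uN)\subset uN$.

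On exterior squares, use the identity in case (i) and $\sigma\wedge1+1\wedge\sigma$ in case (ii). Outside the excluded case this map has a simple pole, so the same computation applies. In case (ii), its leading term sends $x\wedge z$ to $Yx\wedge z$ for $z\in\Nbar_0$. In case (i), $N\cap N'$ is dual to $N+N'$, so it is the preimage of $(\im Y)^\perp$. The image of the leading term is then $(\im Y)\wedge(\im Y)^\perp$, and $(\im Y)^\perp\supset\Nbar_0$.
\end{proof}

For two lattices of height one, self-dual or not, the same estimate reads $\ph y\in u^{(p-1)m}N$ and $\ph y\notin u^2N$. This is impossible for $m\ge1$. So a lattice of height one is unique and has no non-trivial first order deformations. By (W3), for any Noetherian coefficient ring $A$, the Wach lattices of height one are therefore represented by a closed subscheme of $\Spec A$. We call it the \emph{flat locus}. We say that $D$ is \emph{flat} if the flat locus is all of $\Spec A$.

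\subsection{Rigidity}

\begin{prop}\label{prop:rigid}
Suppose that $D$ is not flat, and that $N$ is admissible with $U(N)=0$. Then there are no comparisons with $N$.
\end{prop}

\begin{proof}
The type of $N$ is $(1-p,0,1,p)$. Let $F$ be the kernel of $\ph_-$ on $\Nbar$, and let $\ell=F^\perp$. By self-duality, $C_1=C_{1-p}^\perp$, and $\ell$ is the line which $\ph$ sends to the span of $u^pn_4$ in $\Phi/u\Phi$.

If $y\in N$ lifts an element of $F$, then $\ph y\in N$. Indeed, otherwise $\ph y$ has exact order $j$ with $2-p\le j<0$. Since $\partial\ph y\in N$, its leading coefficient would be an eigenvector of $\Theta$ with eigenvalue $j\not\equiv0,1$.

Assume that there is a comparison. We construct a lattice of height one.

\emph{Step 1: we have $\Nbar_0\subset F$, and hence $\ell\subset\Nbar_0$.} By \eqref{eq:Y}, $\im Y\subset F$. This settles the case where $Y$ has rank two. Otherwise, suppose that $z\in N$ lifts an element of $\Nbar_0$ not in $F$, and let $y$ lift a non-zero element of $\im Y$. Then $\ph z=u^{1-p}n$ with $n\in N$ primitive. Lemma~\ref{lem:compare} gives $\ph y\in N$ and $\ph y\wedge\ph z\in\wedge^2N$. Therefore
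\[\ph y\in\kappa[[u]]n+u^{p-1}N.\]
Now $n\in u\Phi$, and $\Phi\cap u^{p-1}N\subset u\Phi+\kappa u^pn_4$. Hence $\bar y$ spans $\ell$. As $\Nbar_0$ is isotropic, $\bar z\in\ell^\perp=F$. This is a contradiction.

\emph{Step 2: an effective lattice.} Let $\Lambda\subset N$ be the preimage of $\Nbar_0$. It is a Wach lattice, and its operator $\Theta_\Lambda$ is nilpotent. For $y\in\Lambda$, Step 1 gives $\ph y\in N$ and $\partial\ph y=u^{p-1}\ph\,\partial y\in u^{p-1}N$. Hence $\ph\Lambda\subset\Lambda$, and $\Theta_\Lambda$ kills the image of $\ph$.

We claim that the endomorphism $\bar\ph$ of $\Lambda/u\Lambda$ is nilpotent. On $uN/u\Lambda$ it is induced by $\ph_-$, which has rank one and trace $U(N)=0$. This also shows that $C_{1-p}\subset F$, so that $\ell\subset C_1$. The eigenvalues of $\Theta$ on $C_1$ are $1,0,1$, so $\ell=\Nbar_0\cap C_1$. On the quotient $\Lambda/uN=\Nbar_0$, the image of $\bar\ph$ lies in $\Nbar_0\cap C_0\subset\ell$. Finally, a lift of $\ell$ is sent into $N\cap(u\Phi+u^pN)$, so $\bar\ph(\ell)\subset\Nbar_0\cap C_{1-p}=0$. This proves the claim.

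\emph{Step 3: we have $\Theta_\Lambda=0$.} The dual of $\Lambda$ is $u^{-1}\Lambda$, so the type of $\Lambda$ is stable under $a\mapsto p-a$. Its entries are non-negative and divisible by $p$, so it is $(0,0,p,p)$. Choose a basis $y_1,\dots,y_4$ of $\Lambda$ such that $\bar y_1,\bar y_2$ span $\ker\bar\ph$. For $i=1,2$, put $c_i=\ph\,\partial y_i$. Then $\partial\ph y_i=u^{p-1}c_i$ and $\partial c_i\in u^{p-1}\Lambda$. Also $\partial(u^{p-1})\equiv u^{p-1}\bmod u^p$. It follows that
\[\partial(\ph y_i-u^{p-1}c_i)\in\kappa u^pc_i+u^{p+1}\Lambda.\]
By \eqref{eq:basic}, $\partial$ is bijective on $u\Lambda/u^p\Lambda$. So we may write
\[\ph y_i-u^{p-1}c_i=u^pb_i,\qquad b_i\in\Lambda,\qquad \Theta_\Lambda\bar b_i\in\kappa\,\bar\ph\,\Theta_\Lambda\bar y_i.\]
The vectors $u^pb_1,u^pb_2,\ph y_3,\ph y_4$ form a basis of $\ph^*\Lambda$, which has colength $2p$ in $\Lambda$. Thus $b_1,b_2,\ph y_3,\ph y_4$ form a basis of $\Lambda$. Hence $\im\Theta_\Lambda\subset\bar\ph(\im\Theta_\Lambda)$. Since $\bar\ph$ is nilpotent, $\Theta_\Lambda=0$.

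It follows that $N^\flat=\langle u^{-1}y_1,u^{-1}y_2,y_3,y_4\rangle$ is a Wach lattice. Moreover $c_i\in u^p\Lambda$, so $\ph^*N^\flat=\Lambda$. Thus $N^\flat$ has height one, contrary to hypothesis.
\end{proof}

\subsection{Lattices in a flat module}
Now let $D$ be flat, and let $N$ be its lattice of height one. By uniqueness $N$ is self-dual, so it is admissible, with $U(N)=Z_2(N)=0$. By \eqref{eq:basic}, the endomorphism $\bar\ph$ of $\Nbar$ has image $\Nbar_0$ and kernel $\Fil^1$, and $\Nbar_1=\ph_1(\Fil^1)$. Let $\alpha,\beta$ be the eigenvalues of $\bar\ph$ on $\Nbar_0$.

\begin{prop}\label{prop:ordinary}
Suppose that $\alpha\beta\ne0$. Then $N$ has no comparisons of kind {\rm(ii)}. Every other admissible lattice $N'$ has $U(N')\in\{\alpha,\beta\}$ and $Z_2(N')=\alpha\beta$.
\end{prop}

\begin{proof}
For any comparison we have $\bar\ph Y=Y\ph_-$, and $\bar\ph$ is invertible on $\Nbar_0$. So $\ph_-\ne0$ on $\Nbar'$, which excludes kind (ii). Moreover $Y$ has rank one, and $\ph_-$ has $\alpha$ or $\beta$ as an eigenvalue. The same relation on exterior squares shows that $\ph_-$ has the eigenvalue $\alpha\beta$ on $\wedge^2\Nbar'$. Both maps $\ph_-$ have rank one, so these eigenvalues are their traces.
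\end{proof}

\begin{prop}\label{prop:transverse}
Suppose that $D$ has a self-dual Wach lattice $N'$ on which $\Theta$ has eigenvalues $-1,0,1,2$, and such that $\ph N'\subset u^{1-p}N'$ and $\ph(\wedge^2N')\subset u^{-p}\wedge^2N'$. Then $(\dagger)$ fails.
\end{prop}

\begin{proof}
Let $m\ge1$ be minimal with $u^mN'\subset N$. If $y\in u^mN'$ is primitive in $N$, then $\ph y\in u^{(p-1)(m-1)}N$ and $\ph y\notin u^2N$. So $m=1$, and by duality $uN\subset N'$.

Let $Y:\Nbar'\to\Nbar$ be multiplication by $u$. If $Y$ had rank at least two, some element of $u^2\wedge^2N'$ would be primitive in $\wedge^2N$. Its image under $\ph$ would lie in $u^{p-2}\wedge^2N$ but not in $u^3\wedge^2N$, which is absurd. So $Y$ has rank one.

The kernel of $Y$ is a subquotient of $N/u^2N$, on which $\partial$ has eigenvalues $1,0,-1$. So $Y$ is non-zero on $\Nbar'_2$, and therefore $\im Y\subset\Nbar_1$. The relation $\bar\ph Y=Y\ph_-$ gives $\bar\ph(\im Y)\subset\Nbar_0\cap\Nbar_1=0$. Thus $0\ne\im Y\subset\Fil^1\cap\ph_1(\Fil^1)$.
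\end{proof}

\section{Deformations of Galois representations}\label{sec:def}

Fix $\rhobar:G_{\Q_p}\to\GSp_4(k)$ with similitude $\eps^{-1}$. Let $R$ be its universal symplectic lifting ring with this similitude, and let $R/I$ be the flat quotient. Thus $I=R$ if $\rhobar$ is not flat.

Suppose that $\rhobar$ is flat. In a symplectic basis adapted to $\Fil^1$, a lift of its Fontaine--Laffaille module is given by an arbitrary lift of one matrix in $\Sp_4(k)$. Such bases form a torsor under the Siegel parabolic, which has dimension $7$. So $R/I$ is a power series ring over $\OL$ in $10-7+10=13$ variables. Let
\[\xi=(I,\varpi),\]
a prime ideal of $R$. At $\xi$, the elements $\alpha,\beta$ are the eigenvalues of a $2\times2$ block of the universal matrix. They are therefore algebraically independent over $k$.

\subsection{Crystalline lifts and their Hecke operators}
Let $w$ be a positive multiple of $p-1$. Consider all $x:R\to\overline\Z_p$ which are crystalline with Hodge--Tate weights $(-w,0,1,w+1)$. For each of them, write the characteristic polynomial of $p^w\ph$ on $D_{\mathrm{cris}}$ as
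\begin{equation}\label{eq:hecke}
z^4-Uz^3+p^wZ_2z^2-p^{2w+1}Uz+p^{4w+2}.
\end{equation}
Let $R_w\subset\A_w$ be the images of $R$ and $R[U,Z_2]$ in $\prod_x\overline\Z_p$.

Over each finite quotient of $R_w$, the $w$-admissible lattices form a projective subscheme of the affine Grassmannian. As in \cite[\S1]{Kisin}, formal GAGA assembles these into a projective $R_w$-scheme $\mathcal G$. By (W3), there are symplectic $(\ph,\Gamma)$-modules $D$ over the rings $R_w/\varpi^n$, compatible as $n$ varies. Here the pairing and the compatibilities algebraize because schemes of isomorphisms are affine. The scheme $\mathcal G/\varpi^n$ represents the $w$-admissible lattices in $D$, since both objects are proper and have the same formal completion. Similarly, by (W2), the flat locus of $D$ is defined by $I$.

Let $\W\subset\mathcal G$ be the reduced closure of the points supplied by (W1). The functions $U(N)$ and $Z_2(N)$ give an inclusion
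\begin{equation}\label{eq:inclusion}
\A_w\subset\Gamma(\W,\OL_\W).
\end{equation}
So $\A_w$ is finite over $R$, and $\W$ surjects onto the spectrum of each $R$-subalgebra of $\A_w$.

\begin{prop}\label{prop:fibre}
Let $w=p-1$, and let $x:R\to\kappa$ be a homomorphism to an algebraically closed field of characteristic $p$. Write $R_w[Z_2]\otimes_R\kappa=\kappa[z]/(g_x)$.
\begin{enumerate}
\item If $x(I)\ne0$, and $x$ extends to $\A_w$ with $U\mapsto0$, then $g_x$ has degree one.
\item If $\ker x=\xi$, then $g_x$ has no roots other than $0$ and $\alpha\beta$, and $z^2\nmid g_x$. Any extension of $x$ to $R_w[U]$ sends $U$ to $0$, $\alpha$ or $\beta$.
\end{enumerate}
\end{prop}

\begin{proof}
The roots of $g_x$ are the values of $Z_2$ on the fibre $\W_x$. Suppose that a root is attained at a single point of $\W_x$, and that this point is isolated and reduced. The proper map $\W\to\Spec R_w[Z_2]$ then has a reduced point as its geometric fibre, so it is a closed immersion over a neighbourhood. By \eqref{eq:inclusion} it is an isomorphism there. Hence the root is simple. Now apply Proposition~\ref{prop:rigid} for (1), and Proposition~\ref{prop:ordinary} for (2).
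\end{proof}

\subsection{The generic point of the flat locus}

\begin{prop}\label{prop:conductor}
Suppose that $\rhobar$ is flat and that $(p-1)p^n$ divides $w$. Let $R'$ be an Artinian quotient of $(R/\varpi^n)_\xi$, and put $B=(\A_w\otimes_RR')[1/U]$. Then $I\cdot U$ lies in the image of $R'\to B$.
\end{prop}

\begin{proof}
We may assume that $B\ne0$, and we may replace $R'$ by $R'\otimes_RR_w$. We use the following remark twice. If a Wach lattice $N$ is stable under $\ph$, then $\ph$ is topologically nilpotent on $uN$. So an eigenvector of $\ph$ in $N/uN$ with unit eigenvalue lifts uniquely to an eigenvector in $N$. By uniqueness, the lift is fixed by $\gamma$.

\emph{Step 1: invariants at $\xi$.} Over an algebraic closure $\kappa$ of the residue field of $\xi$, the remark gives $\gamma$-invariant eigenvectors $x_\alpha,x_\beta$. The module $\LL[1/u]$ has no $\gamma$-invariants over $\kappa$, because it is a non-trivial $\F_p^\times$-eigenspace in $\kappa((\pi))$, and $\kappa((\pi))^{\gamma=1}=\kappa$. So $x_\alpha,x_\beta$ span a Lagrangian, and the quotient by it has no $\gamma$-invariants. Therefore
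\begin{equation}\label{eq:inv}
D_\kappa^{\gamma=1}=\kappa x_\alpha\oplus\kappa x_\beta.
\end{equation}

Let $A$ be an Artinian local $R_w$-algebra whose residue field is finite over that of $\xi$, and let $a\in A^\times$. Say that $a$ \emph{occurs} over $A$ if $D_A\otimes\LL^w$ has a primitive vector $x$ with $\ph x=ax$ and $\gamma x=x$. Modulo $\varpi^n$, the twist by $\LL^w$ does not change $D_A$.

There is an ideal $\mathfrak i\subset A$ such that $a$ occurs over a finite local $A$-algebra $A'$ exactly when $\mathfrak iA'=0$. Indeed, $(\ph-a,\gamma-1)$ is a map of flat, hence free, $A$-modules. By \eqref{eq:inv}, the kernel of its reduction has dimension at most one. If the kernel is zero, take $\mathfrak i=A$. Otherwise lift a generator to $x_0$. The map is split injective on a complement to $Ax_0$, and $\mathfrak i$ is generated by the coordinates of the image of $x_0$ in the cokernel of this injection.

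\emph{Step 2: $U$ occurs over each local factor of $B$.} Let $\widehat\A$ be the completion of $\A_w$ at a prime above $\xi$ which does not contain $U$. Let $a\in\widehat\A$ be the unit root of \eqref{eq:hecke}, so that $a\equiv U\bmod p^w$. The ideals $\mathfrak i$ of the Artinian quotients of $\widehat\A$ define an ideal of $\widehat\A$.

On $\W$, the lattice $N\otimes\LL^w$ is stable under $\ph$, and its characteristic polynomial modulo $u$ is \eqref{eq:hecke}. By the remark, our ideal dies in the completed local ring at every closed point of $\W\times_{\A_w}\Spec\widehat\A$. By \eqref{eq:inclusion} and flat base change, the ideal is zero. Reducing modulo $\varpi^n$ proves the claim.

\emph{Step 3: the subring generated by $U$.} After a finite \'etale local extension of $R'$, we may assume that its residue field contains $\alpha$ and $\beta$. Let $C=R'[U]\subset B$. By Steps 1 and 2, $C=C_\alpha\times C_\beta$ according to the residue of $U$, where a factor may be zero. Each factor injects into a product of local factors of $B$, so $U$ occurs over it.

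The fibre of $C_\alpha$ over the residue field of $R'$ is defined by $(U-\alpha)^e=0$. If $e\ge2$, we would obtain a Jordan block for $\ph$ in \eqref{eq:inv}. So $C_\alpha=R'/I_\alpha$ for some ideal $I_\alpha$, and likewise $C_\beta=R'/I_\beta$. The cokernel of $R'\to C$ is $A=R'/(I_\alpha+I_\beta)$. It remains to prove that $IA=0$, that is, that $D_A$ is flat.

\emph{Step 4: flatness.} The module $D_A$ has $\gamma$-invariant eigenvectors with eigenvalues $a,b$ lifting $\alpha,\beta$. As in Step 1, they span a Lagrangian summand $P$. So $D_A$ is an extension of $P^\vee\otimes\LL$ by $P$. Let $\mathcal H$ be the evident lattice in $\mathrm{Hom}(P^\vee\otimes\LL,P)$. The extension is given by $y,z\in\mathcal H[1/u]$ with $(\gamma-1)y=(\ph-1)z$.

Since $\ph\mathcal H\subset v^{-1}\mathcal H$, the map $\ph-1$ is bijective on $u\mathcal H$, over any coefficient ring. So we may change the splitting to make the entries of $y$ Laurent polynomials. Then $z$ is determined by $y$ and by $z\bmod u\mathcal H$. The extension therefore descends to a finitely generated subalgebra $A_0\subset A$, in which we may assume that $ab(a^2-1)(b^2-1)(ab-1)$ is invertible.

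Over each finite quotient of $A_0$, the corresponding Galois representation is flat by Kummer theory; compare \cite[Remark 4.7]{CG}. The flat locus is closed, so it is all of $\Spec A_0$.
\end{proof}

\section{Siegel threefolds}\label{sec:siegel}

We keep the normalizations of \cite{CG}, and write $T=T_{p,1}$ and $Q=Q_{p,2}$. Put
\[S_b(A)=H^0(X,\omega^b(-\infty)\otimes A).\]
We use the following results. Their proofs do not depend on the shape of $K$ at the primes of $S$.

\begin{enumerate}
\item[(S1)] (Lan--Suh; \cite[Theorem 5.1]{CG}) If $b\ge4$ and $0\le a-b\le p-4$, then $\omega(a,b)(-\infty)$ has no higher cohomology on $X_k$. In particular, cusp forms of these weights lift to characteristic zero.
\item[(S2)] \cite[Proposition 6.8]{CG} For $a\ge b\ge3$, the Galois representation of a cuspidal eigenform of weight $(a,b)$ in characteristic zero is crystalline, with weights $0,b-2,a-1,a+b-3$. Its Frobenius polynomial is $z^4-Tz^3+p^{b-2}Qz^2-\cdots$.
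\item[(S3)] The commuting operators $T$ and $Q$ act on $S_b(\OL/\varpi^n)$ for $b\ge2$ \cite[Lemma 8.8]{CG}. Moreover, $Q$ is given by cohomological correspondences \cite[\S7]{Pilloni}; see \cite[\S1.3]{CG} for the normalization. It therefore acts on $R\Gamma(X,\omega^2)$ and $R\Gamma(X,\omega^2(-\infty))$, compatibly with changes of tame level and with the Hecke operators away from $p$.
\item[(S4)] \cite[Lemma 7.10 and the proof of Theorem 7.11]{CG} If $\rbar$ is absolutely irreducible, the four spaces $H^i(X_E,\omega^2)_\m$ and $H^i(X_E,\omega^2(-\infty))_\m$, for $i=0,1$, have the same dimension. Indeed, the same representations of $\GSp_4(\mathbb A^\infty)$ contribute to each of them, with the same multiplicities.
\item[(S5)] \cite[Theorem 7.2, Lemmas 7.4 and 7.6]{CG} Let $\Sigma$ be a set of Taylor--Wiles primes. There is a maximal ideal $\m_\Sigma$ above $\m$ at level $X_0(\Sigma)$ for which the localized cohomology groups of $\omega^2(-\infty)$ on $X$ and on $X_0(\Sigma)$ are isomorphic. This holds in degree $0$ with coefficients $E/\OL$, and in degrees $0$ and $1$ with coefficients $k$.
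\end{enumerate}

\section{Galois representations in weight two}\label{sec:galois}

Let $\rbar$ be absolutely irreducible with similitude $\eps^{-1}$, and put $\rhobar=\rbar|G_{\Q_p}$. We consider pairs $(n,w)$ such that either $(n,w)=(1,p-1)$ or $(p-1)p^n\mid w$. Multiplication by a power of the Hasse invariant gives an inclusion
\begin{equation}\label{eq:hasse}
S_2(\OL/\varpi^n)\subset S_{w+2}(\OL)/\varpi^n.
\end{equation}
It preserves $q$-expansions and the Hecke operators away from $p$.

Localize the right side at $\rbar$, using only the operators away from $p$. Its Hecke algebra in characteristic zero is reduced and carries a symplectic lift of $\rbar$. This is how $r_\m$ is constructed; see the proof of \cite[Theorem 6.13]{CG}. That proof also gives the minimal and Taylor--Wiles local conditions at the corresponding levels. It uses ordinarity only for its assertion at $p$.

The similitude of this lift is $\chi\eps^{-2w-1}$, where $\chi$ has $p$-power order and is unramified at $p$. We twist the lift by $\chi^{-1/2}\eps^w$, and divide $T$ and $Q$ by $\chi(\mathrm{Frob}_p)^{1/2}$ and $\chi(\mathrm{Frob}_p)$. This changes neither flatness nor the residual eigenvalues. Note that $\eps^w\equiv1\bmod\varpi^n$.

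A \emph{framing} consists of a ring $\OL'=\OL[[y_1,\dots,y_j]]/(y_1,\dots,y_j)^c$ and a basis of the twisted representation over the Hecke algebra tensored with $\OL'$, symplectic and lifting that of $\rbar$. It makes both sides of \eqref{eq:hasse}, tensored with $\OL'$, into $R$-modules. On the right side, \emph{this action extends to $\A_w$}, with $U$ and $Z_2$ acting as the operators $T$ and $Q$ of weight $w+2$. To see this, lift the basis to the power series ring over the Hecke algebra of weight $w+2$, including the operators at $p$. That ring is detected by its $\overline\Z_p$-points, and these are crystalline by (S2).

\begin{theorem}\label{thm:localglobal}
There is an integer $s$, and if $\rhobar$ is flat there are elements $\psi_n\in R\smallsetminus\xi$, with the following property. For every tame level, every $\m$ above $\rbar$ with $Q\not\equiv\pm1$, and every framing:
\begin{enumerate}
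\item $I^s$ kills $S_2(k)_\m\otimes\OL'$;
\item $\psi_nI$ kills $S_2(\OL/\varpi^n)_\m\otimes\OL'$.
\end{enumerate}
In particular, $\rhobar$ is flat if some $S_2(k)_\m$ is non-zero.
\end{theorem}

\begin{proof}
We use Proposition~\ref{prop:qexp} below. Its assertions remain true after tensoring with the free $\OL$-module $\OL'$. Let $J_n$ be the ideal of the polynomial ring $R[T,Q]$ which kills all the spaces in (2). Then $J_1^n\subset J_n$.

\emph{Step 1: the support.} The operators $U$ and $Z_2$ kill $X_2S_2(k)_\m$, and $X_2$ is injective on $S_2(k)_\m$. So the constant term of every relation between $U$ and $Z_2$ in $\A_{p-1}$ lies in $J_1$.

Next, let $g\in R[z]$ satisfy $g(Z_2)=0$ in $\A_{p-1}$. Write $g\equiv g_0+g_1z$ modulo $z^2-Qz$. For a form $f$ of weight two, we have $0=g(Z_2)f=g_0f+Z_2g_1f$. So $g_0,g_1\in J_1$ by Proposition~\ref{prop:qexp}(1).

Now consider a geometric point of $\Spec R[T,Q]/J_1$, lying over $x:R\to\kappa$. We have shown that $x$ extends to $\A_{p-1}$ with $U\mapsto0$, and that
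\begin{equation}\label{eq:divides}
z(z-Q)\ \text{ divides }\ g_x.
\end{equation}
By Proposition~\ref{prop:fibre}(1), $x(I)=0$. As $R[T,Q]$ is Noetherian, this proves (1).

\emph{Step 2: the Hecke eigenvalues at $\xi$.} Suppose that $\ker x=\xi$. Then \eqref{eq:divides} and Proposition~\ref{prop:fibre}(2) give $Q=\alpha\beta$ at our point. The same proposition gives a polynomial $g\in R[z]$ with $g(U)=0$ in $\A_{p-1}$, whose image in $\kappa[z]$ is non-zero with roots among $0,\alpha,\beta$. Let $\mathsf U$ be the matrix of Proposition~\ref{prop:qexp}(2). By parts (2) and (3) of that proposition, the entries of the row vector $(Q+1,\ T)\,g(\mathsf U)$ lie in $J_1$.

Since $Q+1\ne0$ at our point, $g(\mathsf U)$ is singular there. The matrix $\mathsf U$ has determinant $\alpha\beta$ and trace $T$. So one of its eigenvalues is $\alpha$ or $\beta$, and $T=\alpha+\beta$. The element $\delta=(Q+1)^2-T^2$ therefore takes the value $(\alpha^2-1)(\beta^2-1)\ne0$. We conclude that $Q\delta$ is a unit in $(R[T,Q]/J_n)_\xi$.

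\emph{Step 3: congruences modulo $\varpi^n$.} Take $w=(p-1)p^n$. By (1), we may choose $e$ with $\xi^e\subset J_n$. Let $b\in I$. Apply Proposition~\ref{prop:conductor} to $R'=(R/(\varpi^n,\xi^e))_\xi$ and clear denominators. This gives $a\in R$, $\psi\in R\smallsetminus\xi$ and $m\ge1$ such that
\[U^m(a+\psi bU)\in(\varpi^n,\xi^e)\A_w.\]
This element kills our spaces of weight two, viewed in weight $w+2$ by \eqref{eq:hasse}.

For one such space, let $V$ be the module of all pairs $(af,\psi bf)$. It is stable under the operators $T$ and $Q$ of weight two, and it is killed by $(f_1,f_2)\mapsto U^m(f_1+Uf_2)$. Proposition~\ref{prop:qexp}(4) shows that $Q^{m-1}\delta$ kills $V[\varpi]$. So its $n$th power kills $V$. Thus $(Q^{m-1}\delta)^n\psi b\in J_n$. By Step 2, $b\in(J_n)_\xi$. Applying this to finitely many generators of $I$ proves (2).
\end{proof}

\section{Properties of cohomology groups}

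\subsection{Vanishing in degree two}

\begin{theorem}\label{thm:vanishing}
Suppose that $\rbar$ is absolutely irreducible with similitude $\eps^{-1}$, and that $\rbar|G_{\Q_p}$ is flat and satisfies $(\dagger)$. Then $H^2(X_k,\omega^2)_\m=0$.
\end{theorem}

\begin{proof}
The group $H^2(X_k,\omega^2)$ is Serre dual to $H^1(X_k,\omega(-\infty))$. Let $F$ be the $k$-linear Frobenius of $X_k$. The canonical connection on $F^*\omega=\omega^p$ gives an exact sequence
\[0\to\omega(-\infty)\to F_*\bigl(\omega^p(-\infty)\bigr)\to F_*\bigl(\omega^p(-\infty)\otimes\Omega^1(\log\infty)\bigr).\]
The middle term has no $H^1$, by (S1). By the Kodaira--Spencer isomorphism, $H^1(X_k,\omega(-\infty))$ is therefore a subquotient of $H^0(X_k,\omega(p+2,p)(-\infty))$.

The sequence is compatible with the Hecke correspondences away from $p$, which are \'etale on the interior. Serre duality twists the Galois representation by $\eps$, and the Kodaira--Spencer isomorphism twists it by $\eps^{-1}$. Both identifications exist in characteristic zero, where the twists are read off from central characters. So if the theorem fails, $\rbar$ occurs in weight $(p+2,p)$.

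By (S1) and (S2), after twisting, $\rbar|G_{\Q_p}$ then has a symplectic crystalline lift with similitude $\eps^{-1}$ and weights $(1-p,-1,2,p)$. By (W1), the reduction of its Wach lattice satisfies the hypotheses of Proposition~\ref{prop:transverse}. This contradicts $(\dagger)$.
\end{proof}

\subsection{The balanced property}
Let $\Sigma$ be a set of Taylor--Wiles primes, and let $\Delta$ be a quotient of $\prod_{x\in\Sigma}(\Z/x)^\times$ of $p$-power order. Let $X_\Delta\to X_0(\Sigma)$ be the corresponding \'etale cover. Put
\[H_\Sigma=H^0(X_\Delta,\omega^2(-\infty)\otimes E/\OL)^\vee_{\m_\Sigma}.\]
By (S5), its $\Delta$-coinvariants are $H$.

\begin{prop}\label{prop:balanced}
Under the hypotheses of Theorem~\ref{thm:main}, including one of {\rm(a)} and {\rm(b)}, there is a presentation
\[\OL[\Delta]^d\to\OL[\Delta]^d\to H_\Sigma\to0,\qquad d=\dim_kH/\varpi H.\]
\end{prop}

\begin{proof}
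Write $h^i(\mathcal L)=\dim_kH^i(X_k,\mathcal L)_\m$. Let $\mathcal L$ be $\omega^2$ or $\omega^2(-\infty)$. If $H^2(X,\mathcal L)_\m$ is torsion free, then (S4) and the universal coefficient sequence give $h^1(\mathcal L)=h^0(\mathcal L)$. We claim that
\[h^1(\omega^2(-\infty))\le h^0(\omega^2(-\infty))=d.\]
In case (b) this is now immediate. In case (a), Theorem~\ref{thm:vanishing} gives $h^1(\omega^2)=h^0(\omega^2)$, so it is enough to show that $H^0(\infty_k,\omega^2)_\m=0$. A section on the boundary is constant on the fibres of the map to the minimal compactification. It is thus determined by elliptic modular forms of weight two on the boundary curves. By the Hecke equivariance of Siegel's operator, the resulting Galois representations are sums of two-dimensional ones. This proves the claim.

Finally, consider the Hochschild--Serre spectral sequence
\[\mathrm{Ext}^i_{\OL[\Delta]}\bigl(k,H^j(X_\Delta,\omega^2(-\infty)\otimes E/\OL)_{\m_\Sigma}\bigr)\Rightarrow H^{i+j}(X_0(\Sigma)_k,\omega^2(-\infty))_{\m_\Sigma}.\]
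Together with (S5), it shows that $H_\Sigma$ needs exactly $d$ generators, and that $\mathrm{Tor}_1^{\OL[\Delta]}(H_\Sigma,k)$ has dimension at most $h^1(\omega^2(-\infty))\le d$.
\end{proof}

\section{$q$-expansions of Siegel modular forms}

We recall the formal operators of \cite[\S8.3]{CG}. Fourier coefficients $a(f,P)$ are indexed by binary quadratic forms $P$. We use all cusps at once and suppress the usual permutation of the cusps. The operators are rescaled by the central character as in \S\ref{sec:galois}. Modulo $p$,
\[a(Uf,P)=a(f,pP),\qquad a(X_2f,P)=\left(\frac{\mathrm{disc}\,P}{p}\right)a(f,P).\]
The coefficient $a(Zf,P)$ is a sum over the isotropic lines of $P$ modulo $p$. In particular, it vanishes when $P$ is \emph{inert}, meaning that $\mathrm{disc}\,P$ is a non-square modulo $p$. The operator $Z_2=UZ$ involves only coefficients whose discriminant is divisible by $p$. Thus
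\[UX_2=Z_2X_2=0,\qquad X_2^3=X_2\pmod p.\]
By \cite[Lemmas 8.3, 8.4 and 8.12]{CG}, we have $T\equiv U$ and $Q\equiv Z_2$ modulo $p^w$ in weight $w+2$. So the notation agrees with that of \S\ref{sec:galois}. In weight two,
\[T\equiv U+Z,\qquad Q\equiv Z_2+X_2\pmod p.\]
We also use the injectivity of the theta operator \cite[Theorem 8.10]{CG}, in the following form.

\begin{enumerate}
\item[($*$)] A form of weight $2$ or $p+1$ over $k$ is zero if all of its coefficients of discriminant prime to $p$ vanish.
\end{enumerate}

\begin{prop}\label{prop:qexp}
Suppose that $Q^2-1$ is invertible on $M=S_2(k)_\m$. View $M$ inside $S_{p+1}(k)$, and let $T$ and $Q$ denote the operators of weight two.
\begin{enumerate}
\item The maps $(f_1,f_2)\mapsto f_1+X_2f_2$ and $(f_1,f_2)\mapsto f_1+Z_2f_2$ are injective on $M^2$. For $f\in M$, we have $Z_2^2f=Z_2Qf$.
\item Define $\iota(f_1,f_2)=Z_2f_1+Uf_2$ on column vectors in $M^2$. Then
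\[U\iota=\iota\,\mathsf U,\qquad\mathsf U=\begin{pmatrix}0&-1\\Q&T\end{pmatrix}.\]
\item If $\iota(f_1,f_2)=0$, then $(Q+1)f_1+Tf_2=0$, and $\delta=(Q+1)^2-T^2$ kills $f_1$ and $f_2$.
\item If $U^m(f_1+Uf_2)=0$ with $m\ge1$, then $Q^{m-1}\delta$ kills $f_1$ and $f_2$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that $f_1+X_2f_2=0$. Then $g=X_2f_2$ lies in $M$. We have $Qg=X_2g$, and then $Q^2g=X_2^2g=g$. So $g=0$, and $f_2=0$ by ($*$). The other assertions follow from $Z_2=Q-X_2$ on $M$.

(2) We have $UZ_2f=UQf$ and $U^2f=UTf-Z_2f$ for $f\in M$.

(3) We have $\iota(f_1,f_2)=Qf_1-X_2f_1+Tf_2-Zf_2$. So the inert coefficients of $g=(Q+1)f_1+Tf_2$ vanish. Then ($*$) applies to the form $g-X_2g$ of weight $p+1$, which is therefore zero. By (1), $g=0$. By (2), the same conclusion holds for the pair $(-f_2,Qf_1+Tf_2)=(-f_2,-f_1)$. Hence $Tf_1+(Q+1)f_2=0$ as well, and $\delta$ kills both forms.

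(4) We have $U^m(f_1+Uf_2)=\iota\,\mathsf U^{m-1}(-f_2,f_1+Tf_2)$, and $\det\mathsf U=Q$. Now apply (3).
\end{proof}

\section{Modularity lifting}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:localglobal}, $\rbar|G_{\Q_p}$ is flat. We patch deformations with similitude $\eps^{-1}$, imposing \emph{no condition at $p$}.

\emph{Taylor--Wiles data.} Fix a sufficiently large integer $t$. By the big image hypothesis, for each $N$ there is a set $\Sigma_N$ of $t$ Taylor--Wiles primes, all congruent to $1$ modulo $p^N$, which kills the dual Selmer group with relaxed conditions at $S\cup\{p\}$. This is the argument of \cite[Proposition 4.10]{CG}, which kills one global class at a time. Take $\Delta_N=(\Z/p^N)^t$.

In the Greenberg--Wiles formula, each prime of $\Sigma_N$ contributes $1$, the infinite place contributes $-4$, and a minimal local condition contributes $0$ \cite[proof of Proposition 4.9]{CG}. So the framed global deformation ring is generated by $t-4$ elements over the local lifting rings at the framed places. Thus the Hecke modules are modules over $R_\infty=R\,\widehat\otimes_\OL B$, with $10+j$ framing variables, where $B$ and $j$ are as follows.
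\begin{itemize}
\item For (1), frame at $S\cup\{p\}$, and let $j=10\,\#S$. Let $B$ be the power series ring in $t-4$ variables over the completed tensor product of the $\OL$-flat quotients of the unrestricted lifting rings at $S$. These quotients have relative dimension $10$ \cite{BG}. The action factors through them by \eqref{eq:hasse}.
\item For (2), frame only at $p$ and impose the minimal conditions at $S$. Let $j=0$ and $B=\OL[[x_1,\dots,x_{t-4}]]$.
\end{itemize}
In both cases $\dim B/\varpi=t-4+j$. Let $S_\infty$ be the power series ring over $\OL$ in the $t$ diamond variables and the $10+j$ framing variables, with augmentation ideal $\mathfrak a$.

The diamond operators come from inertia at $\Sigma_N$, as in the proof of \cite[Theorem 9.1]{CG}. We patch the framed modules $H_{\Sigma_N}$ together with the presentations of Proposition~\ref{prop:balanced}, by the construction in the proof of \cite[Proposition 2.3]{CG0}. This gives an $R_\infty$-module $M_\infty$, on which $S_\infty$ acts through $R_\infty$, together with an exact sequence and an isomorphism
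\[S_\infty^d\to S_\infty^d\to M_\infty\to0,\qquad M_\infty/\mathfrak aM_\infty\cong H.\]
The annihilators in Theorem~\ref{thm:localglobal} do not depend on $N$. Hence $I^s$ kills $M_\infty/\varpi$, and $\psi_nI$ kills $M_\infty/\varpi^n$.

\emph{Depth.} The first of these facts gives
\[\dim M_\infty/\varpi\le\dim R_\infty/\xi R_\infty=13+(t-4+j)=\dim S_\infty-2.\]
So $M_\infty$ is a non-zero torsion $S_\infty$-module, and its square presentation matrix is injective. By the Auslander--Buchsbaum formula, $M_\infty$ is Cohen--Macaulay of dimension $\dim S_\infty-1$. The inequality then shows that $\varpi$ is regular on $M_\infty$.

Consequently $M_\infty/\varpi^n$ is Cohen--Macaulay of dimension $\dim S_\infty-2$. Its associated primes are therefore minimal primes of
\[R_\infty/\xi R_\infty\cong(B/\varpi)[[z_1,\dots,z_{13}]].\]
These meet $R/\xi=k[[z_1,\dots,z_{13}]]$ in zero. So $\psi_n$ is regular on $M_\infty/\varpi^n$, and $I$ kills this module. As $n$ is arbitrary,
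\[IM_\infty=0.\]
In particular $IH=0$. Since $\T$ acts faithfully on $H$, this proves (1).

\emph{The minimal case.} Here $R_\infty/IR_\infty$ is regular of dimension $t+10=\dim M_\infty$. So $M_\infty$ is free over it, and $H$ is free over $R_\infty/(I,\mathfrak a)$. The action on $H$ factors through the surjections
\[R_\infty/(I,\mathfrak a)\to\Rmin\to\T.\]
Since $H\ne0$, both maps are isomorphisms. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
By Theorem~\ref{thm:main}, $r$ defines a homomorphism $\T\to\OL/\varpi^n$, and $H\otimes_\T\OL/\varpi^n$ is non-zero and free over $\OL/\varpi^n$. Its dual is the eigenspace of $r$ in $S_2(\OL/\varpi^n)_\m$. This space therefore contains an element of exact order $\varpi^n$, which is the required form. Over $\OL$, argue in the same way using $S_2(\OL)_\m=\mathrm{Hom}_\OL(H,\OL)$.
\end{proof}

\end{document}
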